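\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptionS}{Assumption S}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\X{{\mathbb X}}
\def\A{{\mathcal A}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\P{{\mathcal P}}
\def\W{{\mathcal W}}
\def\x{{\mathbf x}}
\def\div{\mathrm{div}}
\def\Sym{\mathrm{Sym}\,}
\def\negl{O(n^{-\infty})}

\title[Uniform-in-time chaos around the Dean--Kawasaki equation]{Sharp uniform-in-time propagation of chaos around the Dean--Kawasaki equation}
\author{Claude}
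\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n$ mean field diffusions on the torus, with an arbitrary smooth interaction and at an arbitrary positive temperature. The McKean--Vlasov equation does not in general approximate such a system uniformly in time. We prove that the Dean--Kawasaki equation does. A version of this equation with only $n^\varepsilon$ Fourier modes reproduces smooth statistics of the empirical measure with an error smaller than every power of $1/n$, uniformly in time. As a consequence, the law of $k$ particles stays forever within relative entropy $O((k/n)^2)$ of a mixture of product measures computed from this equation. No smallness, convexity, gradient structure or stability is assumed. The proof combines a multiplicative error bound, obtained by a cavity expansion, with the fact that the particle system retains only $O(\log n)$ bits of information about its past.
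\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long-time behavior of the particle system
\begin{align}
dX^i_t=b(X^i_t,L_t)\,dt+\sqrt2\,dB^i_t,\qquad L_t=\frac1n\sum_{j=1}^n\delta_{X^j_t},\qquad i=1,\dots,n, \label{eq:particles}
\end{align}
on the torus $\T^d=\R^d/\mathbb Z^d$. Here $b(x,m)=\int b(x,y)\,m(dy)$ for a smooth kernel $b$, and the $B^i$ are independent Brownian motions. Any other positive temperature reduces to this one by a time change. On bounded time intervals, $L_t$ converges as $n\to\infty$ to the solution of the McKean--Vlasov equation
\begin{align}
\partial_t\mu_t=\Delta\mu_t-\div\big(\mu_t\,b(\cdot,\mu_t)\big), \label{eq:MV}
\end{align}
and the law $P^k_t$ of $(X^1_t,\dots,X^k_t)$ converges to $\mu_t^{\otimes k}$. This is \emph{propagation of chaos} \cite{Sznitman}.

Lacker \cite{Lacker} found that the optimal rate in relative entropy is $H(P^k_t\,|\,\mu_t^{\otimes k})=O((k/n)^2)$. Lacker and Le Flem \cite{LLF} made this bound uniform in time, assuming a log-Sobolev inequality and a high enough temperature. Extensions appear in \cite{ArneseLacker,MRW,Wang}, and uniform bounds on the weak error in \cite{DelarueTse}. All of these rely on some form of stability of \eqref{eq:MV}. Some hypothesis is unavoidable, as \cite{LLF} explains with the Kuramoto model: the particle system has a single invariant law, whereas \eqref{eq:MV} may have several stable equilibria, a continuum of equilibria, or periodic orbits.

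Without global stability, long times have been studied one mechanism at a time. Dawson \cite{Dawson} described critical fluctuations at times of order $\sqrt n$, and Bertini, Giacomin and Poquet \cite{BGP} described phase diffusion at times of order $n$. For metastable systems, Monmarch\'e \cite{Monmarche} proved propagation of chaos up to exponentially long times for quadratic interactions. Confinement near stable equilibria is studied in \cite{CAC}, a conditioned Curie--Weiss model in \cite{JLB}, and transitions between wells on the circle in \cite{Banerjee}. Each of these works starts from information about the phase portrait of the limit equation.

Fluctuating hydrodynamics proposes a single model for all of these phenomena, the equation of Dean \cite{Dean} and Kawasaki \cite{Kawasaki}. With $\Pi$ denoting the projection on frequencies at most $K$, and $\Xi$ a vector-valued cylindrical Wiener process, its Galerkin version is
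\begin{align}
d\rho_t=\big[\Delta\rho_t-\Pi\,\div\big(\rho_t\,b(\cdot,\rho_t)\big)\big]dt+\sqrt{2/n}\;\Pi\,\div\big(\sqrt{\rho_t}\,d\Xi_t\big). \label{eq:DK}
\end{align}
A cutoff is necessary, since without one the only solutions are the empirical measures themselves \cite{KLvR}. Cornalba and Fischer \cite{CF} showed for independent particles that discretized Dean--Kawasaki equations are accurate to arbitrarily high order, and \cite{CFIR} extended this to interacting particles. See \cite{DKP} for another regularization and \cite{FG} for large deviations. For general interactions, the error bounds known to us hold on bounded time intervals, which is too short to see any of the phenomena above.

We prove that \eqref{eq:DK}, with $K=n^\delta$ and a rejection rule which keeps the density positive, is accurate \emph{for all time and for every smooth $b$}. Theorem \ref{th:weak} states that
\[
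\sup_{t\ge0}|\E F(L_t)-\E F(\rho_t)|\le C_an^{-a}\qquad\text{for every }a>0
\]
and every smooth functional $F$. Theorem \ref{th:chaos} deduces that
\[
\sup_{t\ge0}H\big(P^k_t\,\big|\,\E[\bar\mu_t^{\otimes k}]\big)\le C(k/n)^2,
\]
where $\bar\mu_t$ is obtained by running \eqref{eq:MV} for one unit of time from $\rho_{t-1}$. Thus the estimate of \cite{LLF} survives with no structural assumption, once the limit is allowed to be random.

The difficulty is that the system may take a time $e^{cn}$ to equilibrate. An error of $n^{-a}$ per unit time cannot be summed over such a period, and events of probability $e^{-cn}$ cannot be discarded. The proof addresses this in two parts.

The first part shows that \emph{relative} errors in the transition kernel are amplified by at most a power of $n$, over any time horizon. For the stationary law of a finite Markov chain, it is classical that the amplification is bounded by a multiple of the number of states \cite{OCinneide}. We show that the particle system behaves as if it had polynomially many states: after time $C\log n$, its law is within relative entropy $C\log n$ of one fixed measure, whatever the initial condition. This uses the covering argument behind exponential attractors \cite{EMZ}. We deduce that the law varies slowly in $\log t$, in the spirit of the Dmitriev--Dynkin bound on eigenvalues of stochastic matrices \cite{DD}. The errors are then summed with a convex potential, an argument related to the weight lemma of \cite{BRRY} for branching programs.

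The second part shows that the relative error of \eqref{eq:DK} is smaller than every power of $1/n$. The key point is that after a polynomial time, \emph{every} positive solution of the $n$-particle backward equation is locally close to a smooth function of the empirical measure, with an error proportional to its own value. We prove this by conditioning on all but a few particles, as in the cavity method \cite{MPV}, and applying the pathwise transformation of robust filtering \cite{Clark}.

Section \ref{se:results} states the results. Sections \ref{se:stability} and \ref{se:cavity} carry out the two parts just described. Sections \ref{se:weak} and \ref{se:chaos} prove the two theorems, and Appendix \ref{se:appendix} collects standard estimates.

\section{Main results and examples}\label{se:results}

Write $\P$ for the probability measures on $\T^d$, $\langle m,g\rangle=\int g\,dm$, and $\W_p$ for the Wasserstein distances. Measures are identified with their densities. Relative entropy is denoted $H(\cdot\,|\,\cdot)$, and $\chi^2(m'\,|\,m)=\int(dm'/dm-1)^2dm$. The norm $\|g\|_{C^\ell}$ is the \emph{maximum} of the sup norms of the partial derivatives of order at most $\ell$.

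Constants $c,C>0$ never depend on $(n,k,t)$. They may depend on the data and on the order of differentiation or accuracy being considered. We write $\negl$ for a quantity bounded by $C_an^{-a}$ for every $a$. Throughout, $n$ is sufficiently large.

\subsection{General setup and main results}

\begin{assumptionS}
The kernel $b:\T^d\times\T^d\to\R^d$ is $C^\infty$. The initial positions are i.i.d.\ with a smooth, strictly positive density $\mu_0$. The cutoff is $K=\lfloor n^\delta\rfloor$ for some $0<\delta\le\delta_d$, where $\delta_d>0$ is a small constant depending only on $d$.
\end{assumptionS}

Let $E_K$ be the space of real trigonometric polynomials with frequencies $|\xi|_\infty\le K$, and let $\Pi$ be the orthogonal projection on $E_K$. Equation \eqref{eq:DK} means that $\rho_t\in E_K$ and that, for each $g\in E_K$,
\[
\langle\rho_t,g\rangle-\int_0^t\langle\rho_s,\Delta g+b(\cdot,\rho_s)\cdot\nabla g\rangle\,ds
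\quad\text{is a martingale with bracket}\quad\frac2n\int_0^t\langle\rho_s,|\nabla g|^2\rangle\,ds.
\]
As long as $\rho_t>0$, this is a finite-dimensional diffusion with smooth coefficients.

Let $\G_r$ be the set of probability densities in $E_K$ with values in $[1/r,r]$, and put $\kappa=\log n$. A path of duration one is \emph{accepted} if it stays in the interior of $\G_{\kappa^2}$ and ends in $\G_\kappa$. We define the \emph{Dean--Kawasaki process} as follows. Set $\rho_0=\Pi L_0$ if this lies in $\G_\kappa$, and $\rho_0=1$ otherwise. On each interval $[j,j+1]$, run \eqref{eq:DK} from $\rho_j$, conditioned on acceptance. In other words, a rejected step is repeated with fresh noise. We will see that a given step is rejected with probability $\negl$.

Let $S_t$ be the solution map of \eqref{eq:MV}. Define $\bar\mu_t=S_t\mu_0$ for $t<1$, and $\bar\mu_t=S_1\rho_{t-1}$ for $t\ge1$.

\begin{theorem}\label{th:chaos}
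Under Assumption S, there is a constant $C$ such that
\[
H\big(P^k_t\,\big|\,\E[\bar\mu_t^{\otimes k}]\big)\le C(k/n)^2,\qquad\text{for all }t\ge0,\ k=1,\dots,n.
\]
\end{theorem}

This follows from a much more precise statement about the empirical measure. We call $F:\P\to\R$ an \emph{observable} if it has linear functional derivatives $\delta^jF(m;z_1,\dots,z_j)$ of every order, and
\begin{align}
\sup_{m\in\P}\|\delta^jF(m;\cdot)\|_{C^\ell}\le A_{j,\ell}\,n^{j/2},\qquad j,\ell\ge0. \label{eq:observable}
\end{align}
The function $F$ may depend on $n$, but the constants $A_{j,\ell}$ may not. The factor $n^{j/2}$ allows observables to resolve fluctuations, as in $F(m)=\cos(\sqrt n\langle m,g\rangle)$.

\begin{theorem}\label{th:weak}
Under Assumption S, for every $a>0$ there is a constant $C$ such that every $F$ satisfying \eqref{eq:observable} obeys
\[
|\E F(L_t)-\E F(\rho_t)|\le Cn^{-a},\qquad\text{for all }t\ge0.
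\]
\end{theorem}

\begin{remark}
The constants depend on $b$ only through bounds on its derivatives. In particular, the drift $b_0(x_i)+\frac1{n-1}\sum_{j\ne i}b(x_i,x_j)$ of \cite{LLF} is covered, by using the kernel $b_0(x)+\frac n{n-1}b(x,y)-\frac1{n-1}b(x,x)$.
\end{remark}

\begin{remark}
The rejection rule is part of the model. We do not treat other ways of continuing \eqref{eq:DK} when positivity is lost. The proof also uses the compactness of the torus and the smoothness of $b$ throughout.
\end{remark}

\subsection{The Kuramoto model}

\begin{example}
Let $d=1$ and $b(x,y)=-\lambda\sin2\pi(x-y)$. In the variables $r_j=\langle\rho,e^{2\pi ijx}\rangle$, equation \eqref{eq:DK} reads
\[
dr_j=\big[-4\pi^2j^2r_j+\pi\lambda j(r_1r_{j-1}-\bar r_1r_{j+1})\big]dt+d\M_j,\qquad d\langle\M_j,\overline{\M_l}\rangle=\frac{8\pi^2jl}n\,r_{j-l}\,dt,
\]
with $r_j=0$ for $|j|>K$. The phase transition occurs at $\lambda=4\pi$. The estimate of \cite{LLF} requires $\lambda$ to be well below this value, and it fails above it. Theorems \ref{th:chaos} and \ref{th:weak} hold for every $\lambda$, including the critical one. They do not require $F$ to be rotation invariant, and they allow $\mu_0$ to be the unstable uniform state.
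\end{example}

\begin{remark}
No choice of mixture can improve the exponent of $n$ in Theorem \ref{th:chaos}. Take $\lambda=-2\pi$. The invariant law then has density proportional to $e^{-Y/2}$, where $Y=n|\langle L,e^{2\pi ix}\rangle|^2$. Under Lebesgue measure $Y$ converges to a standard exponential variable, so $\E Y\to2/3$ at equilibrium. Hence $\E\cos2\pi(X^1-X^2)\sim-1/(3n)$. This expectation is nonnegative under any mixture of i.i.d.\ laws. By Pinsker's inequality, $P^2_t$ has relative entropy at least $c/n^2$ with respect to every such mixture when $t$ is large.
\end{remark}

\section{A stability estimate}\label{se:stability}

Let $\X=(\T^d)^n$, and write $L_x$ for the empirical measure of $x\in\X$. Let $\A$ and $Q_t$ be the generator and semigroup of \eqref{eq:particles}. From now on,
\[
T:=n^2,\qquad\|\cdot\|:=\|\cdot\|_{H^{-d-3}(\T^d)},\qquad\|\cdot\|_*:=\|\cdot\|_{H^{-d-2}(\T^d)}.
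\]

\subsection{Logarithmic memory}

\begin{lemma}\label{le:memory}
There is a probability measure $\nu$ on $\X$ such that $H(Q_t(x,\cdot)\,|\,\nu)\le C\log n$ for all $x\in\X$ and $t\ge C\log n$. Consequently, there is $M\le n^C$ such that, for all $x\in\X$, $t\ge T$ and Borel sets $B$,
\begin{align}
Q_t(x,B)\ge3/4\quad\Longrightarrow\quad\nu(B)\ge1/M. \label{eq:Doeblin}
\end{align}
\end{lemma}

\begin{proof}
We track $L_j$ at integer times using a bounded number of bits per step. By Lemma \ref{le:MV}, there is $A\ge1$ with $\|S_1m-S_1m'\|_*\le A\|m-m'\|$, and the variables $\xi_j=\|L_{j+1}-S_1L_j\|_*$ satisfy $\E\xi_j^2\le C/n$. By compact embedding, there is $N_0$ such that each set
\[
\{m'\in\P:\|m'-S_1m\|_*\le4Ar\},\qquad m\in\P,\ r>0,
\]
is covered by $N_0$ balls of $\|\cdot\|$-radius $r$ with centers in $\P$. Fix such covers.

Let $m_0$ be Lebesgue measure, and let $r_0$ be a power of two exceeding twice the $\|\cdot\|_*$-diameter of $\P$. Suppose that $\|L_j-m_j\|\le r_j$. Let $r_{j+1}$ be the least integer power of two with
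\[
r_{j+1}\ge r_j/2\qquad\text{and}\qquad4Ar_{j+1}\ge\|L_{j+1}-S_1m_j\|_*.
\]
Let $m_{j+1}$ be the first center, in the cover attached to $(m_j,r_{j+1})$, for which $\|L_{j+1}-m_{j+1}\|\le r_{j+1}$.

Since $\|L_{j+1}-S_1m_j\|_*\le Ar_j+\xi_j$, minimality gives $r_{j+1}\le r_j/2+\xi_j$. Thus $r_j\le r_0$ always, and $\E r_j^2\le C/n$ for $j\ge J:=\lceil C_1\log n\rceil$, where $C_1$ is large. The nonnegative integers $1+\log_2(r_{j+1}/r_j)$, $j<2J$, have sum at most $2J$. Therefore the word $\omega=(m_j,r_j)_{j\le2J}$ lies in a set $\Omega$, independent of $x$, with $|\Omega|\le(4N_0)^{2J}\le n^C$.

Let $\PP$ be the law of \eqref{eq:particles} on $[0,2J]$, started from $x$. Define $\bar\PP$ by changing the drift on $[j,j+1)$ to $b(\cdot,S_{t-j}m_j)$, for $J\le j<2J$. By Girsanov's theorem and Lemma \ref{le:MV},
\[
H(\PP\,|\,\bar\PP)\le Cn\sum_{j=J}^{2J-1}\int_j^{j+1}\E\|L_t-S_{t-j}m_j\|^2dt\le CJ.
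\]
For fixed $\omega\in\Omega$, define $\PP^\omega$ like $\bar\PP$, but with the deterministic word $\omega$. These two measures agree on the event that the word equals $\omega$, so $\bar\PP\le\sum_\omega\PP^\omega$.

Under $\PP^\omega$ the particles move independently after time $J$. By Lemma \ref{le:one}, their law at time $2J$ is at most $(1+Ce^{-cJ})^n(\mu^\omega)^{\otimes n}\le2(\mu^\omega)^{\otimes n}$, for some $\mu^\omega\in\P$ independent of $x$. With $\nu=|\Omega|^{-1}\sum_\omega(\mu^\omega)^{\otimes n}$, we obtain
\[
H(Q_{2J}(x,\cdot)\,|\,\nu)\le CJ+\log(2|\Omega|)\le C\log n.
\]
Convexity extends this to later times. Finally, \eqref{eq:Doeblin} follows from the inequality $P(B)\log(1/\nu(B))\le H(P\,|\,\nu)+\log2$.
\end{proof}

\subsection{Slow variation in time}

\begin{lemma}\label{le:slow}
For $0<s<t$ and bounded measurable $f$, we have $\|Q_tf-Q_sf\|_\infty\le n^C\log(t/s)\|f\|_\infty$.
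\end{lemma}

\begin{proof}
We claim that there is $\Lambda\le n^C$ such that, for real $\omega\ne0$ and smooth complex $f$,
\begin{align}
\|(\A-i\omega)f\|_\infty\ge|\omega|\,\|f\|_\infty/\Lambda. \label{eq:resolvent}
\end{align}
Normalize so that $\|f\|_\infty=f(x)=1$ for some $x$, and write the left side as $\eta|\omega|$. We may assume $\eta\le1$.

By Duhamel's formula, $|Q_tf(x)-e^{i\omega t}|\le\eta|\omega|t$. Since $|f|\le1$, this gives $Q_t(|f-e^{i\omega t}|^2)(x)\le2\eta|\omega|t$. Let $t$ range over $[T,T+2\pi/|\omega|]$, and put $r^2=8\eta(|\omega|T+2\pi)$. Chebyshev's inequality and \eqref{eq:Doeblin} show that $\nu(|f-z|\le r)\ge1/M$ for every $z$ on the unit circle. There are at least $1/r$ disjoint discs of radius $r$ centered on the circle, so $r\ge1/M$. This proves \eqref{eq:resolvent} for $|\omega|\le n^4$.

For $|\omega|>n^4$, put $g=(\Delta-i\omega)f$. The heat semigroup on $\X$ satisfies $\|\Delta e^{s\Delta}f\|_\infty\le nd/s$, and hence
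\[
|\omega|(1-s\|g\|_\infty)\le|\omega|\,\|e^{s\Delta}f\|_\infty\le nd/s+\|g\|_\infty.
\]
Taking $s=2nd/|\omega|$ yields $\|g\|_\infty\ge|\omega|/(6nd)$. The drift of $\A$ has Euclidean norm at most $C\sqrt n$, and $\||\nabla f|\|_\infty^2\le C\|\Delta f\|_\infty$ with a dimension-free constant. It follows that $\|\Delta f\|_\infty\le C|\omega|$, and then that $\|g\|_\infty\le\eta|\omega|+C\sqrt{n|\omega|}$. So $\eta\ge c/n$, and \eqref{eq:resolvent} is proved.

As $\A$ has compact resolvent on $C(\X)$, \eqref{eq:resolvent} bounds $(i\omega-\A)^{-1}$. A Neumann series and the Hille--Yosida bound then show that $z(z-\A)^{-1}$ has norm at most $C\Lambda$ on and to the right of the contour $\Gamma=\{\mathrm{Re}\,z=-|\mathrm{Im}\,z|/(2\Lambda)\}$. Therefore
\[
\A Q_t=\frac1{2\pi i}\int_\Gamma e^{zt}z(z-\A)^{-1}dz
\]
has norm at most $C\Lambda^2/t$. Integrating in $t$ gives the claim for continuous $f$, and thus for measurable $f$.
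\end{proof}

\subsection{Summing the errors}

In the next statement we abbreviate $Q=Q_T$.

\begin{proposition}\label{pr:stability}
There is a constant $C$ with the following property. Let $\tilde Q$ be a Markov kernel on some space, let $\x$ be a measurable map from that space to $\X$, and let $\epsilon\le n^{-C}$. Suppose that
\begin{align}
|\tilde Q(w\circ\x)-(Qw)\circ\x|\le\epsilon\,(Qw)\circ\x \label{eq:relative}
\end{align}
whenever $w=(Qf_1)(Qf_2)$ with $f_1,f_2\ge0$ bounded and measurable. Then, for all $N\ge0$ and measurable $0\le g\le1$,
\[
|\tilde Q^N((Qg)\circ\x)-(Q^{N+1}g)\circ\x|\le n^C\epsilon+e^{-n}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{le:many} and Doeblin's argument, there is $N_1\le e^{Cn}$ such that $Q^{N_1+1}g$ has oscillation at most $e^{-n}$. The case $N>N_1$ thus follows from the case $N=N_1$. So let $1\le N\le N_1$; we prove the bound $n^C\epsilon$.

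Let $x_j$ be the image under $\x$ of a chain with kernel $\tilde Q$ and a fixed starting point. Set
\[
v_j=Q^{N+1-j}g,\qquad d_j(x)=\int|v_{j+1}(y)-v_j(x)|\,Q(x,dy),\qquad D_j=\E d_j(x_j),\qquad D=\sum_{j=0}^ND_j.
\]
The function
\[
\iint|v_{j+1}(y)-v_{j+1}(y')|\,Q(\cdot,dy)Q(\cdot,dy')=2\int_0^1(Q1_{\{v_{j+1}>s\}})(Q1_{\{v_{j+1}\le s\}})\,ds
\]
lies between $d_j$ and $2d_j$, and \eqref{eq:relative} applies to it. Hence, for $j<N$,
\begin{align}
\tfrac14D_{j+1}\le\E[Qd_{j+1}(x_j)]\le4D_{j+1}. \label{eq:Gini}
\end{align}
Let $\chi:[0,1]\to\R$ be Lipschitz. Condition on the state at time $j$, and apply \eqref{eq:relative} with $f_1=(\chi(v_{j+2})-\chi(v_j(x_j)))^\pm$ and $f_2=1$. The triangle inequality and \eqref{eq:Gini} give
\begin{align}
\big|\E[Q(\chi\circ v_{j+2})(x_{j+1})]-\E[Q^2(\chi\circ v_{j+2})(x_j)]\big|\le\epsilon\,\mathrm{Lip}(\chi)(D_j+4D_{j+1}). \label{eq:chi}
\end{align}
For $\chi(s)=s$, summing over $j$ yields $|\E v_N(x_N)-v_0(x_0)|\le5\epsilon D$. It remains to show that $D\le n^C$.

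Let $\psi$ be the even function with $\psi(0)=0$ and $\psi''(s)=1/(|s|+1/N)$. On $[-1,1]$ it is Lipschitz with constant $\lambda=\log(1+N)\le Cn$. Define the convex functions
\[
\chi_j(s)=\int\psi(s-v_j(y))\,\nu(dy),\qquad s\in[0,1].
\]
We claim that
\begin{align}
Q(\chi_{j+1}\circ v_{j+1})\ge\chi_{j+1}\circ v_j+\frac{d_j-1/N}{12M}. \label{eq:gain}
\end{align}
Fix $x$, and let $Z=v_{j+1}(Y)$ with $Y\sim Q(x,\cdot)$. Its mean is $m=v_j(x)$, and $\E|Z-m|=d_j(x)=:\sigma$. If $\sigma<1/N$, the claim follows from Jensen's inequality. Otherwise, for $|h-m|\le4\sigma$ we have $\psi''(s-h)\ge1/(6\sigma)$ whenever $|s-m|\le\sigma$. Thus
\[
\psi(Z-h)-\psi(m-h)-\psi'(m-h)(Z-m)\ge\tfrac16\big(|Z-m|-\sigma/2\big),
\]
and so $\E\psi(Z-h)-\psi(m-h)\ge\sigma/12$. For all other $h$ this difference is nonnegative. Markov's inequality and \eqref{eq:Doeblin} give $\nu(|v_{j+1}-m|\le4\sigma)\ge1/M$, and \eqref{eq:gain} follows.

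Now put $a_j=\E[Q(\chi_{j+1}\circ v_{j+1})(x_j)]\in[0,\lambda]$. Using \eqref{eq:chi}, \eqref{eq:gain} and \eqref{eq:Gini} in turn, we find
\[
a_{j+1}-a_j\ge\frac{D_{j+1}-4/N}{48M}-\lambda\|v_{j+2}-v_{j+1}\|_\infty-\epsilon\lambda(D_j+4D_{j+1}).
\]
Lemma \ref{le:slow} gives $\sum_j\|v_{j+2}-v_{j+1}\|_\infty\le1+n^C\lambda$. Summing over $j<N$ therefore yields $(D-5)/(48M)\le n^C+5\epsilon\lambda D$. If $\epsilon\le1/(480M\lambda)$, the last term can be absorbed, and $D\le n^C$.
\end{proof}

\section{The cavity expansion}\label{se:cavity}

To verify \eqref{eq:relative}, we need to understand the functions $Q_tf$ even where they are exponentially small. We first describe how they depend on a small group of particles.

\subsection{Regular families}

Let $k\le n^{1/8}$, and let $\Sym G$ denote the average of $G(z_1,\dots,z_k)$ over permutations of its arguments. A function on $(\T^d)^k$ is \emph{$(\ell,A)$-elementary} if it has the form
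\begin{align}
\exp\Big(\sum_{i=1}^k\varphi(z_i)\Big)\big(1+\Sym G(z)+r(z)\big), \label{eq:elementary}
\end{align}
where $G$ depends on at most $A$ of the $z_i$, and
\[
\|\varphi\|_{C^\ell}\le A,\qquad\|G\|_{C^\ell}\le An^{-1/4},\qquad\|r\|_{C^\ell}\le An^{-\ell}.
\]
Let $\K(\ell,A)$ be the closed convex cone in $C^\ell$ generated by these functions. Every $g\in\K(\ell,A)$ satisfies
\begin{align}
|\partial^\alpha g|\le Cg,\qquad|\alpha|\le\ell. \label{eq:logderiv}
\end{align}

Consider a family of positive smooth functions on $\X$, indexed by $n$ and possibly by other parameters. We call it \emph{regular} if for every $\ell$ there is $A$ with the following property: for large $n$, freezing all but at most $n^{1/8}$ of the particles in any member produces an element of $\K(\ell,A)$. By \eqref{eq:logderiv}, the members of a regular family satisfy
\begin{align}
\|f\|_{C^\ell}\le e^{Cn}\min f. \label{eq:crude}
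\end{align}

We will use the following observation several times. If each $G_\alpha$ depends on at most $A$ variables, then relabeling shows that $\sum_\alpha\Sym G_\alpha=\Sym G$, where $G$ depends on at most $A$ variables and $\|G\|_{C^\ell}\le\sum_\alpha\|G_\alpha\|_{C^\ell}$.

\begin{lemma}\label{le:algebra}
The products of members of two regular families form a regular family. The functions $x\mapsto F(L_x)$, with $F\ge1$ satisfying \eqref{eq:observable}, form a regular family.
\end{lemma}

\begin{proof}
The first claim follows from the observation above and the identity $(\Sym G)(\Sym G')=\Sym(G\,\Sym G')$. For the second, write $L_x=m+\frac1n\sum_{i\le k}(\delta_{z_i}-\delta_0)$, with $m\in\P$ independent of $z$, and expand $F/F(m)$ around $m$. The $j$-th Taylor term is the symmetrization of a function of at most $j$ variables, with $C^\ell$ norm at most $C(k/\sqrt n)^j\le Cn^{-3j/8}$. The integral remainder of order $j$ obeys the same bound in $C^\ell$. Stop at $j=3\ell$.
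\end{proof}

\subsection{The semigroup creates and preserves regularity}

\begin{proposition}\label{pr:cavity}
{\ }
\begin{enumerate}
\item The functions $Q_tf$, with $t\ge T$ and with $f\ge0$ bounded and not a.e.\ zero, form a regular family.
\item If $f$ ranges over a regular family, then the functions $Q_tf$, $t\ge0$, form a regular family.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), replace $(f,t)$ by $(Q_{t-T+1}f,T-1)$. Then \eqref{eq:crude} holds, by Lemma \ref{le:many}. Once (1) is proved, we may assume $t\le T$ in case (2). So in both cases $t\le T$ and \eqref{eq:crude} holds. Fix $\ell\ge2$, write $x=(z,y)$ with $z\in(\T^d)^k$, and put $u(z)=Q_tf(z,y)$. We show that $u\in\K(\ell-1,C)$.

\emph{Step 1: Conditioning on the other particles.} Let $(Z,Y)$ start from $(z,y)$ and solve \eqref{eq:particles}, except that the term $\frac1n\sum_{i\le k}b(Y^j,Z^i)$ is removed from the drift of each $Y^j$, $j>k$. Then $Y$ is a function of $(B^j)_{j>k}$ and does not depend on $z$. Define
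\[
V_s(\zeta)=\frac1{\sqrt2\,n}\sum_{j>k}\int_0^sb(Y^j_r,\zeta)\cdot dB^j_r,\qquad c_s(\zeta,\zeta')=-\frac1{4n}\sum_{j>k}b(Y^j_s,\zeta)\cdot b(Y^j_s,\zeta').
\]
By Girsanov's theorem, the true dynamics are recovered with the density
\[
\mathcal D=\exp\Big(\sum_{i\le k}\int_0^tV(ds,Z^i_s)+\frac1n\sum_{i,l\le k}\int_0^tc_s(Z^i_s,Z^l_s)\,ds\Big),
\]
so that $u(z)=\E[\mathcal Df(Z_t,Y_t)]$. Let $v_s=\int_0^se^{r-s}dV_r$. Since $V$ and $Z^i$ have no cross variation, integration by parts in each Fourier mode gives
\[
\int_0^tV(ds,Z^i_s)=v_t(Z^i_t)+\int_0^t(v_s-\Delta v_s)(Z^i_s)\,ds-\int_0^t\nabla v_s(Z^i_s)\cdot dZ^i_s.
\]
Now condition on $(B^j)_{j>k}$, remove the last integral by Girsanov's theorem, and apply the Feynman--Kac formula. We obtain $u(z)=\E\Theta_0(z)$, where $\Theta_t(z)=e^{\sum_iv_t(z_i)}f(z,Y_t)$ and
\[
-\partial_s\Theta=\sum_{i\le k}\big(\Delta_i+\hat\beta_s(z_i)\cdot\nabla_i+q_s(z_i)\big)\Theta+\frac1n\sum_{i,l\le k}\big(b(z_i,z_l)\cdot\nabla_i+\hat c_s(z_i,z_l)\big)\Theta.
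\]
With $\beta_s=\frac1n\sum_{j>k}b(\cdot,Y^j_s)$, the coefficients are
\[
\hat\beta=\beta-2\nabla v,\qquad q=v-\Delta v+|\nabla v|^2-\beta\cdot\nabla v,\qquad\hat c(\zeta,\zeta')=c(\zeta,\zeta')-b(\zeta,\zeta')\cdot\nabla v(\zeta).
\]

\emph{Step 2: A good event.} Let $E=\{\sup_{s\le t}\|v_s\|_{C^{\ell+5}}\le R\}$, with $R$ a large constant. Under the measure with density $\mathcal D$, and for each $p$, the Fourier coefficient of $V$ at frequency $\xi$ has drift at most $C(1+|\xi|)^{-p}$. Its bracket grows at rate at most $Cn^{-1}(1+|\xi|)^{-2p}$. Moreover, $\|v_s\|_{C^{\ell+5}}$ is bounded by a constant times the largest increment of $V$ over a time at most one. Apply the exponential martingale inequality to each mode on each unit interval, with threshold $cR(1+|\xi|)^{1-p}$ and $p$ large. A union bound gives
\begin{align}
\E[1_{E^c}\Theta_0(z)]\le\|f\|_\infty\E[\mathcal D1_{E^c}]\le CTe^{-cR^2n}\|f\|_\infty. \label{eq:bad}
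\end{align}
In Steps 3 and 4 we show that $\Theta_0\in\K(\ell,C)$ on $E$, with $C$ depending on $R$.

\emph{Step 3: Perturbation theory.} In case (2), linearity and continuity let us assume that $f(\cdot,Y_t)$ is $(\ell+5,A)$-elementary, with exponent $\varphi$ as in \eqref{eq:elementary}. In case (1), set $\varphi=0$. Solve the one-particle equation
\[
-\partial_sh=\Delta h+\hat\beta\cdot\nabla h+qh,\qquad h_t=e^{v_t+\varphi}.
\]
By Lemma \ref{le:one} we have $\max h_s\le C\min h_s$, and then $\|\nabla\log h_s\|_{C^{\ell+2}}\le C$, for all $s\le t$. Write $\Theta_s=\theta_s\prod_ih_s(z_i)$. Then $-\partial_s\theta=(\mathcal L_s+\mathcal B_s)\theta$, where
\[
\mathcal L=\sum_{i\le k}\big(\Delta_i+(\hat\beta+2\nabla\log h)(z_i)\cdot\nabla_i\big),\qquad\mathcal B=\frac1n\sum_{i,l\le k}\big(b(z_i,z_l)\cdot(\nabla_i+\nabla\log h(z_i))+\hat c(z_i,z_l)\big).
\]
Let $U_{s,s'}$ and $U^0_{s,s'}$ be the backward propagators with and without $\mathcal B$. Both preserve positivity.

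The operator $U^0$ is a tensor power of a Markov operator. A derivative of order $\ell$ involves at most $\ell$ particles, so the bounds \eqref{eq:smoothing} hold for $U^0$ with constants independent of $k$. In particular,
\[
\|U^0_{s,s'}\mathcal B_{s'}g\|_{C^\ell}\le C(1\wedge(s'-s))^{-1/2}\,\frac{k^2}n\,\|g\|_{C^\ell}.
\]
Consider the Duhamel series for $U_{s,s'}g$, with $s'-s\le\log^3n$. Since $k^2/n\le n^{-3/4}$, its $j$-th term has norm at most $Cn^{-j/2}\|g\|_{C^\ell}$.

Both $U^0$ and $\mathcal B$ commute with symmetrization. Each summand of $\mathcal B$ introduces at most two new variables, and $U^0$ introduces none. So if $G$ depends on $A$ variables, the $j$-th term for $g=\Sym G$ equals $\Sym G_j$, where $G_j$ depends on at most $A+2j$ variables and $\|G_j\|_{C^\ell}\le Cn^{-j/2}\|G\|_{C^\ell}$. Truncating at $j=2\ell$, we conclude:
\begin{itemize}
\item[($*$)] Over times at most $\log^3n$, $U$ maps $(\ell,A)$-elementary functions with zero exponent to $(\ell,C)$-elementary functions with zero exponent.
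\end{itemize}
This proves $\Theta_0\in\K(\ell,C)$ in case (2) when $t\le\log^3n$.

\emph{Step 4: Forgetting the terminal condition.} Suppose $t>\log^3n$. Divide $[0,t]$ into blocks with lengths between $\log^2n$ and $2\log^2n$. By Step 3 and the mixing bound in Lemma \ref{le:one}, the propagator over one block satisfies
\begin{align}
\|Ug-\langle\gamma,g\rangle\|_{C^\ell}\le Cn^{-1/2}\|g\|_{C^\ell} \label{eq:rankone}
\end{align}
for some probability measure $\gamma$. Call a function \emph{flat} if some positive multiple of it is within $n^{-1/5}$ of $1$ in $C^\ell$. By \eqref{eq:rankone}, one block maps a flat function to a multiple of $1+O(n^{-1/2})$.

For $g>0$, let $[g]=\inf_{c\in\R}\|g-c\|_{C^\ell}/\min g$. If $\theta'$ is flat, then $g\mapsto U(\theta'g)/U\theta'$ is a Markov operator, so it fixes constants and does not decrease minima. Applying \eqref{eq:rankone} to $\theta'(g-c)$ and to $\theta'$ shows that
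\begin{align}
\big[U(\theta'g)/U\theta'\big]\le n^{-1/3}[g]. \label{eq:contract}
\end{align}

Let $s_1\le\log^3n$ be the right endpoint of block number $3\ell$, counted from time $0$. We claim that $\theta_{s_1}$ is flat. In case (2) this holds because $\theta_t$ is flat. In case (1) we have $[\theta_t]\le e^{Cn}$, and there are more than $n$ blocks in $[s_1,t]$. The claim then follows by iterating \eqref{eq:contract} with $\theta'=U_{\cdot,t}1$.

Iterating \eqref{eq:contract} on $[0,s_1]$, now with $\theta'=U_{\cdot,s_1}1$, shows that $\theta_0$ is a positive multiple of $(1+r)U_{0,s_1}1$ with $\|r\|_{C^\ell}\le Cn^{-\ell}$. By ($*$), $\Theta_0\in\K(\ell,C)$.

\emph{Step 5: The bad event.} We now know that $u_1:=\E[1_E\Theta_0]\in\K(\ell,C)$. Let $u_2=u-u_1$. By Lemma \ref{le:many}, \eqref{eq:logderiv} and \eqref{eq:crude}, we have $\|u_2\|_{C^\ell}\le C_Re^{C_1n}\min f$, with $C_1$ independent of $R$. Interpolate this with \eqref{eq:bad} and choose $R$ large. This gives $\|u_2\|_{C^{\ell-1}}\le e^{-n}\min f\le e^{-n}\min u$. Hence $u=u_1(1+r)$ with $\|r\|_{C^{\ell-1}}\le Ce^{-n}$. Multiplication by $1+r$ changes only the remainder in \eqref{eq:elementary}, so $u\in\K(\ell-1,C)$.
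\end{proof}

\subsection{From a few particles to all of them}

Call $x\in\X$ \emph{spread} if every point of $\T^d$ is within distance $1/K$ of some $x_i$. For a function $\Phi(\zeta,\zeta')$, let $\nabla\nabla'\Phi$ be the matrix of mixed second derivatives. The next lemma says that at a spread configuration, a regular function agrees to second order with a smooth function of the empirical measure.

\begin{lemma}\label{le:jets}
Fix a regular family and $a,\ell\ge1$. For each member $u$ and each spread $x$, there are a function $\phi$ on $\T^d$ and a symmetric function $\Phi$ on $(\T^d)^2$ such that $\|\phi\|_{C^\ell}+\|\Phi\|_{C^\ell}\le Cu(x)$ and, for all $i,j\le n$,
\begin{align}
|\nabla_iu(x)-\nabla\phi(x_i)|+\big|\nabla_i\nabla_ju(x)-\nabla\nabla'\Phi(x_i,x_j)-\delta_{ij}\nabla^2\phi(x_i)\big|\le n^{-a}u(x). \label{eq:jets}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $u(x)=1$ and that $\ell$ is as large as we wish. By inclusion--exclusion, the function $\Sym G$ in \eqref{eq:elementary} is a polynomial of bounded degree in $\frac1k\sum_i\delta_{z_i}$, with kernels bounded in $C^\ell$. Apart from the term $r$, an elementary function is therefore a smooth function of $\sum_i\delta_{z_i}$. Its first two functional derivatives are bounded in $C^\ell$ by $C$ times its value, and by the chain rule they satisfy \eqref{eq:jets} with relative error $Cn^{-\ell}$.

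This property passes to positive combinations and, after increasing $C$, to their limits. So for each set $I$ of at most $n^{1/8}$ indices there is a pair $(\phi_I,\Phi_I)$, bounded in $C^\ell$, which satisfies \eqref{eq:jets} for $i,j\in I$ with error $Cn^{-\ell}$.

Choose a set $I_0$ of at most $CK^d$ indices whose positions form a $2/K$-net. The pairs $(x_i,x_j)$ with distinct $i,j\in I_0$ then form a $C/K$-net of $(\T^d)^2$. For any $C/K$-net $\mathcal N$, interpolation gives
\[
\|g\|_\infty\le\max_{\mathcal N}|g|+CK^{-1}\|\nabla g\|_\infty\le\max_{\mathcal N}|g|+\tfrac12\|g\|_\infty+CK^{2-\ell}\|g\|_{C^{\ell-2}}.
\]
Given $i,j$, let $I=I_0\cup\{i,j\}$. Apply this inequality to $\nabla(\phi_I-\phi_{I_0})$ and to $\nabla\nabla'(\Phi_I-\Phi_{I_0})$. Both are $O(K^{2-\ell})$, and by interpolation $\nabla^2(\phi_I-\phi_{I_0})=O(K^{3-\ell})$. Thus $(\phi_{I_0},\Phi_{I_0})$ satisfies \eqref{eq:jets} for all $i,j$, once $\ell$ is large.
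\end{proof}

\section{Proof of the weak error bound}\label{se:weak}

This section proves Theorem \ref{th:weak}. We write $C_d$ for exponents which depend only on $d$.

\subsection{From densities to configurations}

\begin{lemma}\label{le:section}
There is a smooth map $\x:\G_{\kappa^2}\to\X$, with first and second derivatives bounded by $n^C$, such that $\W_1(L_{\x(\rho)},\rho)\le Cn^{-1/(2d)}$ and
\begin{align}
\big|\partial_\rho^j\langle L_{\x(\rho)}-\rho,g\rangle\big|\le Cn^{1-\ell/(2d)}\|g\|_{C^{\ell+2}},\qquad j=0,1,2,\quad\ell>d. \label{eq:quadrature}
\end{align}
Here $\partial_\rho^j$ is any partial derivative of order $j$ in the Fourier coefficients of $\rho$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n^{1/d}\rfloor$, and consider the Korobov lattice $z_i=\frac in(1,m,\dots,m^{d-1})\in\T^d$. If $0<|\xi|_\infty<m$, then $0<|\xi\cdot(1,m,\dots,m^{d-1})|<n$. So the average over the $z_i$ integrates these frequencies exactly, and
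\[
\Big|\frac1n\sum_ig(z_i)-\int g\Big|\le C\min\big(m^{d-\ell}\|g\|_{C^\ell},\ m^{-1}\mathrm{Lip}(g)\big).
\]
The second bound uses Jackson's approximation theorem.

Let $\rho^{(l)}$ be the marginal of $\rho$ on the first $l$ coordinates, with $\rho^{(0)}=1$. The Knothe--Rosenblatt map
\[
R_\rho(\zeta)_l=\int_0^{\zeta_l}\frac{\rho^{(l)}(\zeta_1,\dots,\zeta_{l-1},s)}{\rho^{(l-1)}(\zeta_1,\dots,\zeta_{l-1})}\,ds
\]
is a diffeomorphism of $\T^d$ which sends $\rho$ to Lebesgue measure. Its derivatives of order $p$ in $(\zeta,\rho)$ are $O(K^{2p})$, by Bernstein's inequality. Its Jacobian matrix is triangular, with diagonal entries at least $\kappa^{-4}$. Hence the derivatives of order $p$ of $R_\rho^{-1}$ are $O(K^{C_dp})$.

Take $\delta_d\le1/(4dC_d)$ and set $\x(\rho)_i=R_\rho^{-1}(z_i)$. The claims follow by applying the quadrature bound to $\partial_\rho^j(g\circ R_\rho^{-1})$.
\end{proof}

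If $x$ is not spread and $\rho\ge\kappa^{-2}$, then $\W_1(L_x,\rho)\ge c\kappa^{-2}K^{-d-1}$. For small $\delta_d$, any $x$ with $\W_1(L_x,\rho)\le Cn^{-1/(10d)}$ is therefore spread. In particular, $\x(\rho)$ is spread.

\subsection{The error in one step}

Let $\tilde P$ be the transition kernel of the chain $(\rho_j)_{j\ge0}$ on $\G_\kappa$.

\begin{lemma}\label{le:step}
Uniformly over $u$ in a regular family and over starting points $\rho\in\G_\kappa$,
\begin{align}
\tilde P(u\circ\x)(\rho)=(1+\negl)\,Q_1u(\x(\rho)). \label{eq:step}
\end{align}
Moreover, $\E_\rho u(\x(\rho_s))=Q_su(\x(\rho))+\negl\|u\|_\infty$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: Generators.} For a function $G$ on $\G_{\kappa^2}$, regard $DG$ and $D^2G$ as elements of $E_K$ and $E_K\otimes E_K$. The generator of \eqref{eq:DK} is
\[
\tilde\A G(\rho)=\Big\langle\rho,\ \Delta DG+b(\cdot,\rho)\cdot\nabla DG+\frac1n\,\mathrm{tr}\,\nabla\nabla'D^2G\Big\rangle,
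\]
where the last term is evaluated on the diagonal $\zeta=\zeta'$. We claim that, on $\G_{\kappa^2}$,
\begin{align}
\tilde\A(u\circ\x)=(\A u)\circ\x+\negl\,u\circ\x,\qquad\|\nabla D\log(u\circ\x)\|_{C^1}\le Cn. \label{eq:consistent}
\end{align}
Fix $\rho$, let $x=\x(\rho)$, and normalize so that $u(x)=1$. Take $(\phi,\Phi)$ from Lemma \ref{le:jets}, and set
\[
G(m)=n\langle m-L_x,\phi\rangle+\frac{n^2}2\langle(m-L_x)^{\otimes2},\Phi\rangle.
\]
Write $\approx$ for equality up to an error which is smaller than any prescribed power of $1/n$ when $a$ and $\ell$ in that lemma are large.

By \eqref{eq:jets}, the functions $u$ and $x'\mapsto G(L_{x'})$ have approximately the same first and second derivatives at $x$. By Lemma \ref{le:section}, the same holds for $u\circ\x$ and $G$ at $\rho$. Therefore
\[
\A u(x)\approx n\big\langle L_x,\Delta\phi+b(\cdot,L_x)\cdot\nabla\phi+\mathrm{tr}\,\nabla\nabla'\Phi\big\rangle,
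\]
and, in mean-zero directions,
\[
D(u\circ\x)(\rho)\approx n\Pi\phi,\qquad D^2(u\circ\x)(\rho)\approx n^2\Pi^{\otimes2}\Phi.
\]
We may replace $L_x$ by $\rho$, thanks to \eqref{eq:quadrature}. We may also drop the projections, since this changes $\phi$ and $\Phi$ by $O(K^{C_d-\ell})$ in $C^2$. This proves \eqref{eq:consistent}.

\emph{Step 2: A change of measure.} For the rest of this proof, $\rho_s$ denotes the unconditioned solution of \eqref{eq:DK} from $\rho$. Let $\tau$ be the minimum of $1$ and its exit time from the interior of $\G_{\kappa^2}$. Put $u_s=(Q_{1-s}u)\circ\x$. By Proposition \ref{pr:cavity}(2) and \eqref{eq:consistent}, we have $(\partial_s+\tilde\A)u_s=\epsilon_su_s$ with $\epsilon_s=\negl$. So
\[
\frac{u_{s\wedge\tau}(\rho_{s\wedge\tau})}{u_0(\rho)}\exp\Big(-\int_0^{s\wedge\tau}\epsilon_r(\rho_r)\,dr\Big)
\]
is a bounded positive martingale. It defines a probability measure $\PP^u$, and
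\begin{align}
\E[u_1(\rho_1);\text{accepted}]=(1+\negl)\,u_0(\rho)\,\PP^u(\text{accepted}). \label{eq:tilt}
\end{align}
By Girsanov's theorem, under $\PP^u$ and up to time $\tau$,
\[
d\rho_s=[\Delta\rho_s-\Pi\,\div(\rho_s\beta_s)]\,ds+d\M_s,\qquad\beta_s=b(\cdot,\rho_s)+\frac2n\nabla D\log u_s(\rho_s).
\]
Here $\|\beta_s\|_{C^1}\le C$ by \eqref{eq:consistent}, and each Fourier coefficient of the martingale $\M$ has bracket at most $CK^2/n$. Consequently $\sup_s\|\M_s\|_{C^2}\le1/K$ with $\PP^u$-probability $1-\negl$.

\emph{Step 3: Acceptance.} We show that this last event implies acceptance. Set $\beta_s=0$ after $\tau$, and solve $\partial_s\bar\rho=\Delta\bar\rho-\div(\bar\rho\beta)$ with $\bar\rho_0=\rho$. The maximum principle gives $1/(C\kappa)\le\bar\rho_s\le C\kappa$, and Lemma \ref{le:one} gives $1/C\le\bar\rho_1\le C$. For $s\le\tau$,
\[
\rho_s-\bar\rho_s=\M_s+\int_0^se^{(s-r)\Delta}\big[\Delta\M_r+(I-\Pi)\div(\rho_r\beta_r)-\div((\rho_r-\bar\rho_r)\beta_r)\big]dr.
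\]
On $L^\infty$, the operator $e^{r\Delta}(I-\Pi)\div$ has norm at most $Cr^{-1/2}\log^dK$ for all $r$, and at most $Ce^{-K}$ for $r\ge1/K$. The singular Gronwall inequality now yields $\|\rho_s-\bar\rho_s\|_\infty\le K^{-1/3}$. Hence there is no exit and $\rho_1\in\G_\kappa$.

Thus $\PP^u(\text{accepted})=1-\negl$. The case $u=1$ shows that rejection has probability $\negl$, and \eqref{eq:step} follows from \eqref{eq:tilt}. For the last claim, apply It\^o's formula to $(Q_{s-r}u)(\x(\rho_r))$ on $[0,s\wedge\tau]$, and note that conditioning changes the law by $\negl$ in total variation.
\end{proof}

\subsection{The initial condition}

\begin{lemma}\label{le:initial}
Outside an event of probability $\negl$, we have $\rho_0=\Pi L_0$ and
\[
|u(X_0)-u(\x(\rho_0))|=\negl\|u\|_\infty,
\]
uniformly over the symmetric members $u$ of a regular family.
\end{lemma}

\begin{proof}
We have $\E\W_1(L_0,\mu_0)\le Cn^{-1/(d+2)}$. By the bounded differences inequality, both $\W_1(L_0,\mu_0)\le n^{-1/(4d)}$ and $\|\Pi L_0-\mu_0\|_\infty\le n^{-1/4}$ hold with probability $1-\negl$. On this event $\rho_0=\Pi L_0$.

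Put $x=X_0$ and $x'=\x(\rho_0)$. Both empirical measures are within $n^{-1/(10d)}$ of $\mu_0$ in $\W_2$. After relabeling, $x'_i=x_i+w_i$ with
\[
r:=\Big(\frac1n\sum_i|w_i|^2\Big)^{1/2}\le2n^{-1/(10d)}.
\]
By \eqref{eq:quadrature} and Bernstein's inequality, $|\langle L_{x'}-L_x,g\rangle|\le\epsilon\|g\|_\infty$ for $g\in E_K$, where $\epsilon=\negl$.

We move $x$ toward $x'$ without changing its low modes. For $s\in[0,1]$, solve
\[
\dot y_i=w_i-\nabla g_s(y_i),\qquad y(0)=x,
\]
where $g_s\in E_K$ has mean zero and is determined by $\sum_i\dot y_i\cdot\nabla g(y_i)=0$ for all $g\in E_K$. Thus $\Pi L_y$ is constant, and $\dot y$ is an orthogonal projection of $w$. In particular $\frac1n\sum_i|y_i-x_i|^2\le r^2$, so $\W_1(L_y,\mu_0)\le Cn^{-1/(10d)}$. For small $\delta_d$, this implies that $y$ is spread and that $\langle L_y,|\nabla g|^2\rangle\ge c\|\nabla g\|_{L^2}^2$ on $E_K$. So the equation is well posed, and
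\[
c\|\nabla g_s\|_{L^2}^2\le\frac1n\sum_iw_i\cdot\nabla g_s(y_i)=\langle L_{x'}-L_x,g_s\rangle+O(r^2\|g_s\|_{C^2}).
\]
It follows that $\max_i|y_i(1)-x'_i|\le\sup_s\|\nabla g_s\|_\infty\le K^{C_d}(\epsilon+r^2)\le K^{C_d}\epsilon+r/K$.

On the other hand, with $\phi$ given by Lemma \ref{le:jets} at $y(s)$,
\[
\frac d{ds}u(y)=\sum_i\dot y_i\cdot\nabla(\phi-\Pi\phi)(y_i)+O(n^{1-a})\|u\|_\infty.
\]
Since $a$ and $\ell$ are arbitrary, this is $\negl\|u\|_\infty$. Repeat the construction $\lceil\log n\rceil$ times, each time starting from the previous endpoint. The total displacement is $O(n^{-1/(10d)})$, so the same estimates apply, and we end within $\negl$ of $x'$. Conclude with \eqref{eq:logderiv}.
\end{proof}

\subsection{Proof of Theorem \ref{th:weak}}

After adding a constant, assume $F\ge1$, and let $f(x)=F(L_x)$. By Lemma \ref{le:algebra} and Proposition \ref{pr:cavity}, the functions $Q_tf$, $t\ge0$, form a bounded, symmetric, regular family. Also $F=f\circ\x+\negl$ on $\G_{\kappa^2}$, by \eqref{eq:quadrature}. Iterating Lemma \ref{le:step} at most $2T$ times gives
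\begin{align}
\E_\rho F(\rho_t)=Q_tf(\x(\rho))+\negl \label{eq:main}
\end{align}
for $t\le2T$ and $\rho\in\G_\kappa$.

For $t>2T$, write $t=NT+s$ with $N$ an integer and $s\in[T,2T)$. By Proposition \ref{pr:cavity} and Lemma \ref{le:algebra}, the functions $Q_j\big((Q_Tf_1)(Q_Tf_2)\big)$, with $j\ge0$ and nonzero $f_1,f_2\ge0$, form a regular family. Iterating \eqref{eq:step} $T$ times shows that $\tilde Q=\tilde P^T$ satisfies \eqref{eq:relative} with $\epsilon=\negl$. Apply \eqref{eq:main} at time $s$, and then Proposition \ref{pr:stability} with $g=Q_{s-T}f/\|f\|_\infty$, to get
\[
\E_\rho F(\rho_t)=\tilde Q^N((Q_sf)\circ\x)(\rho)+\negl=Q_tf(\x(\rho))+\negl.
\]
So \eqref{eq:main} holds uniformly over all $t\ge0$. Finally, Lemma \ref{le:initial} gives
\[
\E F(\rho_t)=\E\,Q_tf(X_0)+\negl=\E F(L_t)+\negl.
\]
This completes the proof. \hfill\qedsymbol

\section{Proof of the entropy bound}\label{se:chaos}

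\subsection{One unit of time}

The next lemma is a version of the theorem of \cite{Lacker} for initial positions that need not be identically distributed. See \cite{LYZ} for related non-exchangeable estimates.

\begin{lemma}\label{le:unit}
Let the $X^i_0$ be independent, with laws $\lambda^i_0$. Put $m_t=S_t(\frac1n\sum_i\lambda^i_0)$, and let $\lambda^i_t$ be the law at time $t$ of the diffusion with generator $\Delta+b(\cdot,m_t)\cdot\nabla$ started from $\lambda^i_0$. Then, for $t\le1$,
\[
H(P^k_t\,|\,\lambda^1_t\otimes\dots\otimes\lambda^k_t)\le C(k/n)^2,\qquad P^n_t(B)\le C\big((\lambda^1_t\otimes\dots\otimes\lambda^n_t)(B)\big)^c,
\]
for all Borel sets $B$. The constants depend only on $b$.
\end{lemma}

\begin{proof}
Let $\eta_s=L_s-m_s$, and let $\mathcal F_s$ be the filtration generated by $(X^1,\dots,X^k)$. As in \cite{Lacker}, projecting the drift on $\mathcal F_s$ and applying Girsanov's theorem bounds the entropy by
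\begin{align}
\frac14\sum_{i\le k}\int_0^1\E\big|\E[b(X^i_t,\eta_t)\,|\,\mathcal F_t]\big|^2dt. \label{eq:pathentropy}
\end{align}
Given $t\le1$ and a smooth function $g$, solve
\[
\partial_sg_s+\Delta g_s+b(\cdot,m_s)\cdot\nabla g_s+\int b(y,\cdot)\cdot\nabla g_s(y)\,m_s(dy)=0,\qquad g_t=g.
\]
Normalize so that $\|g\|_{C^{d+4}}\le1$. Then $\|g_s\|_{C^{d+4}}\le C$, and $N_s=\langle\eta_s,g_s\rangle$ satisfies
\[
dN_s=\alpha_s\,ds+\frac{\sqrt2}n\sum_{j\le n}\nabla g_s(X^j_s)\cdot dB^j_s,\qquad\alpha_s=\langle\eta_s,b(\cdot,\eta_s)\cdot\nabla g_s\rangle=O(\|\eta_s\|^2).
\]
The Fujisaki--Kallianpur--Kunita equation \cite{FKK} for $\hat N_s=\E[N_s\,|\,\mathcal F_s]$ reads
\[
d\hat N_s=\E[\alpha_s\,|\,\mathcal F_s]\,ds+\sum_{i\le k}\Big(\frac{\sqrt2}n\nabla g_s(X^i_s)+\frac1{\sqrt2}\mathrm{Cov}\big(N_s,b(X^i_s,\eta_s)\,\big|\,\mathcal F_s\big)\Big)\cdot dI^i_s,
\]
where the innovations $I^i$ are independent $\mathcal F_s$-Brownian motions.

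By Lemma \ref{le:MV}, $\E\|\eta_s\|^4\le C/n^2$. So the drift and each of the $k$ integrands have $L^2$ norm at most $C/n$. Independence gives $\E\hat N_0^2\le Ck/n^2$, and hence $\E\hat N_t^2\le Ck/n^2$. Expanding $b$ in a Fourier series in its second variable, we conclude that \eqref{eq:pathentropy} is at most $Ck^2/n^2$.

For the second claim, let $\mathcal D$ be the density of the $n$-particle path law with respect to that of the independent diffusions. Under the former law, $\mathcal D=\exp(\M+\frac12\langle\M\rangle)$ for a martingale with $\langle\M\rangle\le Cn\int_0^1\|\eta_s\|^2ds$. By Cauchy--Schwarz and Lemma \ref{le:MV}, we have $\E\mathcal D^p\le(\E e^{(p+2p^2)\langle\M\rangle})^{1/2}\le2$ for small $p>0$. H\"older's inequality gives the claim with $c=p/(1+p)$.
\end{proof}

We also use a theorem of Han and Niles-Weed \cite{HNW}, in the following form. If $\lambda^1,\dots,\lambda^n$ are probability densities with values in $[1/A,A]$ and with average $m$, then
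\begin{align}
\chi^2\big(\Sym(\lambda^1\otimes\dots\otimes\lambda^n)\,\big|\,m^{\otimes n}\big)\le C(A), \label{eq:HNW}
\end{align}
with $C(A)$ independent of $n$. For the $k$-particle marginals this improves to $C(A)(k/n)^2$. Indeed, the Hoeffding decomposition of the density has no terms of order one, and marginalizing multiplies the contribution of order $j\ge2$ by $\binom kj/\binom nj\le(k/n)^2$.

\subsection{Proof of Theorem \ref{th:chaos}}

The case $t<1$ is Lemma \ref{le:unit}. For $t\ge1$, define
\[
R=\E[(S_1L_{t-1})^{\otimes k}],\qquad\tilde R=\E[(S_1\rho_{t-1})^{\otimes k}].
\]

We first compare $P^k_t$ with $R$. Start the system from $x\in\X$, and let $\pi_x$ be the law at time one of $k$ particles sampled without replacement. By exchangeability, $P^k_t=\E\pi_{X_{t-1}}$. Let $\bar\pi_x$ be the corresponding law for the independent diffusions of Lemma \ref{le:unit}, with $\lambda^i_0=\delta_{x_i}$. The bound \eqref{eq:HNW} applies to these, by Lemma \ref{le:one}. The variational formula for entropy gives
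\[
H\big(\pi_x\,|\,(S_1L_x)^{\otimes k}\big)\le2H(\pi_x\,|\,\bar\pi_x)+\chi^2\big(\bar\pi_x\,|\,(S_1L_x)^{\otimes k}\big)\le C(k/n)^2.
\]
Likewise $\pi_x(B)\le C\bar\pi_x(B)^c\le C((S_1L_x)^{\otimes k}(B))^{c/2}$. Averaging over $x$, by convexity and Jensen's inequality, we obtain
\begin{align}
H(P^k_t\,|\,R)\le C(k/n)^2,\qquad P^k_t(B)\le CR(B)^{c/2}. \label{eq:PR}
\end{align}

We next compare $R$ with $\tilde R$. For a Borel set $B$, we claim that $F(m)=(S_1m)^{\otimes k}(B)$ satisfies \eqref{eq:observable}, uniformly in $(B,k)$. Indeed, any spatial derivative of $\delta^jF$ is a sum of a bounded number of terms
\[
\int_B\ \sum_{i_1,\dots,i_p\text{ distinct}}h_1(y_{i_1})\cdots h_p(y_{i_p})\ (S_1m)^{\otimes k}(dy),\qquad p\le j,
\]
where each $h_l$ is a derivative of $S_1m$ divided by $S_1m$. The $h_l$ are bounded, by Lemmas \ref{le:one} and \ref{le:MV}, and they have mean zero under $S_1m$. By orthogonality, the integrand has $L^2$ norm at most $Ck^{p/2}\le Cn^{j/2}$. This proves the claim, and Theorem \ref{th:weak} yields $\|R-\tilde R\|_{L^1}=\negl$.

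Let $B=\{R>(1+n^{-2})\tilde R\}$. Then $R(B)=\negl$, and so $P^k_t(B)=\negl$ by \eqref{eq:PR}. Both $R$ and $\tilde R$ take values in $[e^{-Ck},e^{Ck}]$. Therefore
\[
H(P^k_t\,|\,\tilde R)=H(P^k_t\,|\,R)+\int\log(R/\tilde R)\,dP^k_t\le C(k/n)^2+n^{-2}+CkP^k_t(B)\le C(k/n)^2,
\]
as claimed. \hfill\qedsymbol

\appendix

\section{Standard estimates}\label{se:appendix}

\begin{lemma}\label{le:one}
Let $\beta_s$ be a vector field on $\T^d$, piecewise continuous in time and bounded in $C^\ell$, with $\ell\ge1$. Let $U_{s,t}$ be the transition operator of $\Delta+\beta_s\cdot\nabla$, and let $p_{s,t}$ be its density. For $j\le\ell$,
\begin{align}
\|U_{s,t}g\|_{C^j}\le C\|g\|_{C^j},\qquad\|U_{s,t}g\|_{C^{j+1}}\le C(1\wedge(t-s))^{-1/2}\|g\|_{C^j}. \label{eq:smoothing}
\end{align}
For $t-s\ge1$, we have $1/C\le p_{s,t}\le C$ and $|p_{s,t}(z,y)/p_{s,t}(z',y)-1|\le Ce^{-c(t-s)}$. For $t-s\le2$, these bounds persist if a potential bounded in $C^\ell$ is added to the generator.
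\end{lemma}

\begin{proof}
For bounded times, \eqref{eq:smoothing} follows from Duhamel's formula around the heat semigroup, and the bounds on $p$ are those of Aronson \cite{Aronson}. For longer times, use that $U$ is a contraction on $L^\infty$, together with Doeblin's argument.
\end{proof}

\begin{lemma}\label{le:many}
For $f\ge0$, we have $e^{-Cn}\int f\le Q_1f\le e^{Cn}\int f$. Moreover, $\|Q_1f\|_{C^\ell}\le n^C\|f\|_\infty$, and $\|Q_tf\|_{C^\ell}\le n^C\|f\|_{C^\ell}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
The squared norm and the divergence of the drift are both $O(n)$. Girsanov's theorem and Cauchy--Schwarz therefore give, for $1/4\le s\le1$,
\[
e^{-Cn}\Big(\int\sqrt f\Big)^2\le Q_sf\le e^{Cn}\|f\|_{L^2}.
\]
The upper bound also holds for the adjoint semigroup. By duality, $g=Q_{1/2}f$ satisfies $g\le e^{Cn}\int f$. Since $\int g\ge e^{-Cn}\int f$, we get $(\int\sqrt g)^2\ge(\int g)^2/\|g\|_\infty\ge e^{-Cn}\int f$. Applying $Q_{1/2}$ once more proves the first claim.

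The drift term of $\A$ has norm at most $Cn$ from $C^{j+1}$ to $C^j$. So Duhamel's formula gives \eqref{eq:smoothing} for $Q_s$ when $s\le n^{-3}$. The remaining claims follow by applying this $\ell$ times and using that $Q_t$ is a contraction on $L^\infty$.
\end{proof}

\begin{lemma}\label{le:MV}
Let $t\le1$ and $m,m'\in\P$.
\begin{enumerate}
\item We have $\|S_tm-S_tm'\|+\|S_1m-S_1m'\|_*\le C\|m-m'\|$.
\item The functional derivatives $\delta^jS_1(m;z_1,\dots,z_j)$, and all of their derivatives in $z$, are bounded in $L^\infty(\T^d)$, uniformly in $(m,z)$.
\item If the $X^i_0$ are independent and $\E L_0=m$, then $\E\exp(cn\|L_t-S_tm\|_*^2)\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bilinear map $(\eta,\eta')\mapsto\eta\,b(\cdot,\eta')$ is bounded from $H^s\times H^{s'}$ to $H^s$, for all real $s,s'$. Claim (1) follows from the mild form of \eqref{eq:MV} and the singular Gronwall inequality.

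Differentiating the mild form in $m$ gives a triangular system of linear parabolic equations, whose initial data are zero or derivatives of Dirac masses. The same argument bounds its solutions in a negative Sobolev space on $[0,1]$, and then in every $H^s$ on $[1/2,1]$. This proves (2); see also \cite{Tse}.

For (3), let $\bar X^i$ solve \eqref{eq:particles} with $L_t$ replaced by $S_tm$, and let $\bar L_t$ be their empirical measure. The map $z\mapsto\delta_z$ is Lipschitz for $\|\cdot\|_*$, so Gronwall's inequality gives $\|L_t-\bar L_t\|_*\le C\int_0^1\|\bar L_s-S_sm\|_*ds$. Each $\bar L_s-S_sm$ is an average of $n$ independent, bounded, centered vectors in a Hilbert space. The claim follows from the bounded differences inequality and Jensen's inequality.
\end{proof}

\end{document}
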